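\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Sq}{\mathrm{Sq}^1}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\trel}{\theta^{\mathrm{rel}}}
\newcommand{\hd}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\pf}{\par\medskip\noindent{\it Proof.} }

\begin{document}

\begin{center}
{\Large \bf On the embedding problem for Scholz extensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
\noindent
{\small Abstract: A Scholz extension of $\Q$ with Galois group $H$ has a fundamental class in $H_3(H,\F)$, whose values are arithmetic Chern-Simons invariants. We prove that an embedding problem $E\to H$ with solvable kernel has a proper Scholz solution if and only if this class lifts to $H_3(E,\F)$, and that every lift is the class of such a solution. This determines the obstruction to the Scholz-Reichardt method at the prime $2$ and extends the method to all solvable kernels, with no shrinking. As an application, every countably based prosolvable group of finite exponent is the Galois group of a totally real extension of $\Q$ whose decomposition groups are all cyclic.}

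\medskip
{\small\bf
\begin{center}Contents.\end{center}
\noindent Introduction\\
1. Preliminaries on duality and group cohomology\\
2. Fundamental classes\\
3. Kernels of odd order\\
4. Kernels of exponent two\\
4.1. Existence of presolutions\\
4.2. Linear classes\\
4.3. Elementary cocycles\\
4.4. A decomposition formula\\
4.5. Choice of linking numbers and framings\\
5. Proofs of the main results\\
References}

\hd{Introduction}

In [Sc] and [Re], Scholz and Reichardt realized every finite $\ell$-group, $\ell$ odd, as a Galois group over $\Q$. They solve one embedding problem after another and keep each field in a special class. We call a finite Galois extension $L/\Q$ a {\em Scholz extension of level $N$} if it is totally real and every ramified prime is $\equiv 1 \bmod N$ and has residue degree one. When $N$ is sufficiently divisible, the next embedding problem is then solvable at every place. The point of the method is that it has a global solution which is again a Scholz extension. Neukirch carried the method over to solvable kernels of odd order, and so realized all countably based prosolvable groups of finite odd exponent ([N]).

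For kernels of even order the next Scholz solution need not exist. Shafarevich proved his theorem on solvable groups by a shrinking procedure, which replaces the fields already constructed whenever an obstruction appears ([Sh], [SW]; see also [Sm] for $2$-groups). It does not decide whether a given Scholz extension can be continued. Serre asked whether the Scholz-Reichardt argument can be adapted to $\ell=2$ ([Se; 2.1]). More recently, Harpaz and Wittenberg ([HW]) for supersolvable groups, and Demeio ([D]) for solvable groups, showed that the Brauer-Manin obstruction governs the Grunwald problem. Their proofs avoid shrinking. Their theorems prescribe the behaviour at finitely many places, whereas the Scholz condition concerns all ramified primes.

In this paper we determine exactly when a Scholz extension can be continued, for every solvable kernel. Fix a multiple $N$ of $8$ and set $\Pi:=\Gal(\overline{\Q}/\Q)$. A Scholz extension with a choice of Frobenius lifts at its ramified primes gives a {\em Scholz homomorphism} $\rho:\Pi\to H$. A {\em Scholz solution} for a surjection $\pi:E\to H$ is a Scholz homomorphism which lifts $\rho$ and respects these choices (see 2.1). We construct a correspondence
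$$ \mbox{Scholz homomorphism } \rho:\Pi\to H \;\;\rightsquigarrow\;\; \mbox{fundamental class } \theta(\rho)\in H_3(H,\F), \leqno{(0.1)}$$
which is functorial in $H$. Our main result is as follows.

\st{Theorem 0.2.} {\em Let $\rho:\Pi\to H$ be a surjective Scholz homomorphism to an arbitrary finite group. Let $\pi:E\to H$ be a surjection of finite groups with solvable kernel, where the exponent of $E$ divides $N/4$. Let $\eta\in H_3(E,\F)$. There is a surjective Scholz solution $\varphi:\Pi\to E$ with $\theta(\varphi)=\eta$ if and only if $\pi_*\eta=\theta(\rho)$.}

\medskip
Thus the Scholz-Reichardt induction works for all solvable groups once the equation $\theta=0$ is added to the induction hypothesis. In particular, we obtain a proof of Shafarevich's theorem over $\Q$. Since no earlier field is ever changed, the induction may also be continued indefinitely.

\st{Corollary 0.3.} {\em Let $\rho$ be as in Theorem 0.2.}\\
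(1) {\em Suppose that the exponent of $H$ divides $N/8$. Then all the problems $\pi$ in Theorem 0.2 have Scholz solutions if and only if $\theta(\rho)=0$.}\\
(2) {\em For a finite solvable group $G$ of exponent dividing $N/4$, every element of $H_3(G,\F)$ is the fundamental class of a Scholz homomorphism onto $G$.}\\
(3) {\em Suppose that $\theta(\rho)=0$. Let $\Gamma\to H$ be a continuous surjection with prosolvable kernel, where $\Gamma$ is a countably based profinite group of exponent dividing $N/4$. Then $\rho$ lifts to a surjection $\Pi\to\Gamma$ whose field is totally real, tamely ramified, and has cyclic decomposition groups. In particular, every countably based prosolvable group of finite exponent is the Galois group of such an extension of $\Q$.}

\medskip
The values of $\theta(\rho)$ are arithmetic Chern-Simons invariants in the sense of Kim ([Ki]). From [Ki], [CKKPY] and [HKM] we take the comparison of a global trivialization of a $3$-cocycle with local ones, the behaviour of trivializations under conjugation, and the use of a section of the local torsors to obtain a numerical invariant. For unramified extensions, classes of degree three appear as obstructions to embedding problems in [CS] and as invariants of Galois groups in [SaW]. The necessity in Theorem 0.2 is of the same formal nature. The content of the theorem is the sufficiency.

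The main case is that of a kernel $A$ of exponent $2$, which may be neither central nor split. We first solve the problem with some auxiliary primes at which the Scholz condition fails. The part of the fundamental class which is linear in the solution is adjusted by Chebotarev's theorem. We then add primes whose mutual linking numbers modulo $4$ can be prescribed, although their self-linking cannot. The linking numbers modulo $2$ restore the Scholz condition and correct the class modulo the image of $H_3(A,\F)$. Their second binary digits and the Frobenius lifts correct the rest. The only arithmetic inputs are Chebotarev's theorem and local and global duality. We treat the base field $\Q$ only.

In Section 1 we recall the duality theorems and prove two lemmas on group cohomology. In Section 2 we define fundamental classes. Sections 3 and 4 deal with abelian kernels of odd order and of exponent two. In Section 5 we deduce Theorem 0.2 and Corollary 0.3.

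\medskip\noindent
{\em Notation.} Cochains are continuous and normalized, and omitted coefficients are $\F$. We identify $\F$ with $\frac12\Z/\Z$. For a finite module $M$ we set $M^\vee:=\Hom(M,\F)$ and $M^*:=\Hom(M,\overline{\Q}^\times)$. We write $\Pi_K$ for the absolute Galois group of a number field $K$, and $\Pi_v\subset\Pi$ for a decomposition group at $v$. The character of $\Q(\sqrt{-1})$ is $\chi:\Pi\to\F$. For a $2$-cocycle $g$ on an abelian group, $\Alt(g)(x,y):=g(x,y)+g(y,x)$. This is an alternating bilinear form depending only on the class of $g$.

\hd{1. Preliminaries on duality and group cohomology}

In this section we fix the form in which we use duality, and we describe the classes of degree three on a group extension.

\st{1.1. Duality.} We use the following facts ([Mi; I.4], [NSW; VIII.6]). The local invariants of a class in $H^2(\Pi)$ add up to zero, and the class vanishes if they all do. The restriction $H^3(\Pi)\to H^3(\Pi_\infty)$ is bijective. For a finite $\Pi$-module $M$ we have:

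\medskip\noindent
(1.1.1) The groups $\Sha^2(M)$ and $\Sha^1(M^*)$ of locally trivial classes are dual. If $2M=0$, the pairing of cocycles $\xi$ and $f$ is $\sum_v\inv_v(\beta-s_v\cup f)$, where $d\beta=\xi\cup f$ on $\Pi$ and $ds_v=\xi$ on $\Pi_v$.

\medskip\noindent
(1.1.2) Let ${\cal L}_v\subset H^1(\Pi_v,M)$ be subgroups, almost all equal to the unramified subgroup. Let $W$ be the finite group of $f\in H^1(\Pi,M^*)$ orthogonal to every ${\cal L}_v$. Let $y_v\in H^1(\Pi_v,M)$ be almost all unramified. There is $y\in H^1(\Pi,M)$ with $y-y_v\in{\cal L}_v$ for all $v$ if and only if $\sum_v\inv_v(y_v\cup f)=0$ for all $f\in W$.

\medskip
Fix a primitive $N$-th root of unity $\zeta_N$. A {\em framed prime} is a prime $q\equiv1\bmod N$ together with a choice of $\Pi_q$, of a Frobenius lift $\sigma_q\in\Pi_q$, and of an element $\tau_q$ of the inertia group which multiplies $q^{1/N}$ by $\zeta_N$. Suppose that $\Pi_q$ acts trivially on $M$ and that $N/2$ kills $M$. Identifying $M^*$ with $\Hom(M,\Q/\Z)$ by $\zeta_N$, the formula for the tame symbol gives
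$$ \inv_q(y\cup f)=\pm\bigl(f(\sigma_q)(y(\tau_q))-f(\tau_q)(y(\sigma_q))\bigr), \leqno{(1.1.3)}$$
with a sign independent of $q$. Let $D:=(\Z/4)^2$, with basis $\tau,\sigma$, and map $\Pi_q$ to $D$ by $\tau_q\mapsto\tau$, $\sigma_q\mapsto\sigma$. Then
$$ \inv_q(g)=\Alt(g)(\tau,\sigma)\qquad (g\in Z^2(D)). \leqno{(1.1.4)}$$
Indeed, $H^2(D)$ is spanned by a cup product of characters and two classes of abelian extensions, and the latter vanish on $\Pi_q$ because $q\equiv1\bmod 8$.

\st{1.2. Cohomology relative to the kernel.} Let $G$ be an extension of $H$ by a finite abelian group $B$. The cochains on $G$ which vanish on $B$ form a complex with cohomology $H^*(G,B)$. Its dual is $H_*(G,B)$. Let $\delta:H^n(B)\to H^{n+1}(G,B)$ be the connecting map.

Consider the Hochschild-Serre spectral sequence relative to the base point of the classifying space of $H$. Its column $0$ is zero, its column $1$ is $Z^1(H,H^*(B))$, and its column $p\geq2$ is $H^p(H,H^*(B))$. Hence $c\in H^3(G,B)$ has a {\em leading cocycle}
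$$ (c_h)_{h\in H}\in Z^1(H,H^2(B)),\qquad \mbox{and}\qquad (\delta g)_h=hg-g. $$
If the leading cocycle vanishes, $c$ has a {\em second term} in $H^2(H,B^\vee)$. If this also vanishes, $c$ is inflated from $H^3(H)$. These terms are natural for homomorphisms over $H$.

Suppose that $G=B\rtimes H$, and let $x:G\to B$ be the tautological cocycle. For $b\in Z^2(H,B^\vee)$, the class $b\cup x$ has leading cocycle $0$ and second term $[b]$. For $f\in Z^1(H,B^\vee)$, the class $\Sq(f\cup x)$ has leading cocycle $h\mapsto f(h)^2$. This holds because the term in column $1$ is obtained by restricting to the $1$-skeleton of the base and desuspending, which commutes with the Bockstein $\Sq$.

Now let $E$ be an extension of $H$ by an elementary abelian $2$-group $A$. We call $c\in H^3(E,A)$ {\em linear} if $\Alt(c_h)=0$ for all $h$. Since $H^*(A)$ is the symmetric algebra on $A^\vee$, this means that $c_h=f(h)^2$ for a cocycle $f\in Z^1(H,A^\vee)$. Define $m,m_0:A\rtimes E\to E$ by $m(a,g):=ag$ and $m_0(a,g):=g$.

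\st{Lemma 1.2.1.} {\em For a linear class $c$ there is $b\in Z^2(H,A^\vee)$ such that}
$$ m^*c-m_0^*c=\Sq(f\cup x)+b\cup x \quad\mbox{\em in } H^3(A\rtimes E,A\times A).$$
{\em If $f=0$, then $[b]$ is the second term of $c$.}

\pf The class $m^*c-m_0^*c-\Sq(f\cup x)$ has leading cocycle $0$ and restricts to $0$ on $E$. So its second term is that of some $b\cup x$. After subtracting $b\cup x$ we obtain a class inflated from $H$. It is then a pull-back by $m_0$ which restricts to $0$ on $E$, and so it is $0$. The last assertion follows from naturality. $\Box$

\medskip
Let $R:=(\Z/4)[H]$, and let $P=P_1\oplus\cdots\oplus P_n$, where $P_i=Rp_i$ is free of rank one. Given $a_1,\dots,a_n\in A$, let $\alpha:P\to A$ be the $R$-linear map with $\alpha(p_i)=a_i$. Define homomorphisms $P\rtimes E\to E$ by
$$ m(p,g):=\alpha(p)g,\qquad m_i(p,g):=\alpha(p^{(i)})g,\qquad m_0(p,g):=g, $$
where $p^{(i)}$ is the component of $p$ in $P_i$. For a cochain $c$ on $E$ or on $A$, we set
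$$ \tilde c:=m^*c-\sum_{i=1}^n m_i^*c+(n-1)m_0^*c .$$
Let $M:=\bigoplus_{i<j}P_i^\vee\otimes P_j^\vee\subset H^2(P\times A)$. It is a free $\F[H]$-module. For $Q\in H^2(A)$ we have $\tilde Q\in M$, and its component on $P_i\times P_j$ is the bilinear form $\Alt(Q)(\alpha p,\alpha p')$.

\st{Lemma 1.2.2.} (1) {\em If $c\in H^3(E,A)$, then $\tilde c=\delta g$ for some $g\in M$ with $hg-g=\widetilde{c_h}$ for all $h\in H$.}\\
(2) {\em If $c\in H^3(E)$ and $c|_A=\Sq Q$ with $Q\in H^2(A)$, then $\tilde c=0$ in $H^3(P\rtimes E)$.}

\pf The endomorphisms of $P\rtimes E$ which kill some of the $P_i$ are commuting idempotents over $H$. They split both the absolute and the relative spectral sequence into summands indexed by the subsets of $\{1,\dots,n\}$. The class $\tilde c$ lies in the sum over subsets with at least two elements. The corresponding part of $H^q(P\times A)$ is $0$ for $q\leq1$ and $M$ for $q=2$.

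In (1), $\tilde c$ is therefore determined by its leading cocycle, which is a coboundary because $H^1(H,M)=0$. In (2), $\tilde c$ is determined by its restriction $\Sq\tilde Q$ to $P\times A$. This is zero, because every character $P\to\F$ lifts to $\Z/4$. $\Box$

\hd{2. Fundamental classes}

In this section we define the class (0.1) and a relative version of it.

\st{2.1. Scholz homomorphisms.} Let $T$ be a finite set of framed primes. A homomorphism $\rho$ from $\Pi$ to a finite group $G$ is a {\em Scholz homomorphism on $T$} if it is trivial on $\Pi_\infty$, unramified outside $T$, tame at $T$, and
$$ \rho(\sigma_q)=1,\qquad \rho(\tau_q)^{N/4}=1\qquad(q\in T). \leqno{(2.1.1)}$$
A Scholz extension of level $N$ whose group has exponent dividing $N/4$ gives such a homomorphism, once we choose the $\sigma_q$ to act trivially on it. A {\em Scholz solution} for $\pi:E\to G$ is a lift $\varphi:\Pi\to E$ of $\rho$ which is a Scholz homomorphism on a set of framed primes containing $T$.

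We define a quotient $C_v$ of $\Pi_v$ through which $\rho$ factors. For $v\in T$ it is the cyclic quotient of order $N/2$ in which $\sigma_v$ is trivial. For finite $v\notin T$ it is the unramified quotient $\widehat{\Z}$, and $C_\infty:=1$. Inflation from $\Z/n$ to $\Z/2n$ is zero in degrees $\geq2$ for modules killed by $2$. Hence, for any $\F[G]$-module $M$, the maps
$$ H^i(G,M)\to H^i(C_v,M)\;\;(i\geq2)\quad\mbox{and}\quad H^2(C_v)\to H^2(\Pi_v)\quad\mbox{are zero.} \leqno{(2.1.2)}$$

Let $c\in Z^3(G)$. By 1.1 and (2.1.2) there are $\beta\in C^2(\Pi)$ and $\beta_v\in C^2(C_v)$ with $d\beta=\rho^*c$ and $d\beta_v=\rho^*c$. We set
$$ \langle\theta(\rho),c\rangle:=\sum_v\inv_v(\beta-\beta_v)\in\F. \leqno{(2.1.3)}$$
For almost all $v$ the cocycle $\beta-\beta_v$ factors through $\widehat\Z$, so the sum is finite. It is independent of $\beta$ by reciprocity, and of $\beta_v$ by (2.1.2). It is linear in $c$ and vanishes on coboundaries. So it defines the {\em fundamental class} $\theta(\rho)\in H_3(G)$, and $\theta(\pi\circ\rho)=\pi_*\theta(\rho)$ for every homomorphism $\pi$ defined on $G$.

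The class does not change if we add to $T$ a prime at which $\rho$ is trivial, since we may take $\beta_v=0$ there. It does not depend on the choice of $\Pi_v$ for $v\notin T$ either. Indeed, conjugation by $\gamma\in\Pi$ changes $\beta$, up to a coboundary, by the pull-back of a cochain on $G$, namely the transgression of $c$ by $\rho(\gamma)$ ([Ki; Appendices], [HKM; Theorem 1.2.6]). This pull-back can be absorbed in $\beta_v$. We may therefore choose the decomposition group freely whenever we select a new prime.

\st{Lemma 2.1.4.} (1) {\em Let $\varepsilon\in Z^2(G,M)$ and $f\in Z^1(G,M^\vee)$ for an $\F[G]$-module $M$. Let $t_v\in C^1(C_v,M)$ satisfy $dt_v=\rho^*\varepsilon$. Then we may take $\beta_v=t_v\cup\rho^*f$ for $c=\varepsilon\cup f$. If moreover $dt=\rho^*\varepsilon$ on $\Pi$, then}
$$\langle\theta(\rho),\varepsilon\cup f\rangle=\sum_v\inv_v((t-t_v)\cup\rho^*f).$$
(2) {\em If $M=\F$, such a cochain $t$ exists, and}
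$$\langle\theta(\rho),\Sq\varepsilon\rangle=\sum_v\inv_v(\chi\cup(t-t_v)).$$

\pf (1) Take $\beta=t\cup\rho^*f$.\\
(2) The class of $\rho^*\varepsilon$ is locally trivial, so $t$ exists. Lift $\varepsilon,t,t_v$ to cochains $\hat\varepsilon,\hat t,\hat t_v$ with values in $\{0,1\}\subset\Z/4$. Then $\Sq\varepsilon$ is represented by $\frac12d\hat\varepsilon$. We take $\beta=\frac12(\rho^*\hat\varepsilon-d\hat t)$ and $\beta_v=\frac12(\rho^*\hat\varepsilon-d\hat t_v)$. Their difference represents $\Sq(t-t_v)=(t-t_v)^2=\chi\cup(t-t_v)$. $\Box$

\st{Example 2.1.5.} Suppose that $\Q(\sqrt{q_1},\sqrt{q_2},\sqrt{q_3})$ is a Scholz extension, and let $u_1,u_2,u_3$ be the coordinates of $(\Z/2)^3$. By Lemma 2.1.4 (1), $\langle\theta(\rho),u_1u_2u_3\rangle$ is the Frobenius of $q_3$ in R\'edei's dihedral field for $q_1,q_2$. This is R\'edei's triple symbol ([Rd]).

\st{2.2. Presolutions.} From now on $\rho:\Pi\to H$ is a surjective Scholz homomorphism on $T$, and $L$ is its field. We set $F:=L(\zeta_N)$. Since $L$ is unramified at the primes dividing $N$, we have $\Gal(F/\Q)=H\times(\Z/N)^\times$. A prime is called {\em split} if it splits completely in $F$.

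Let $G$ be an extension of $H$ by a finite abelian group $B$. A {\em presolution} is a lift $\Phi:\Pi\to G$ of $\rho$, together with a finite set $U$ of split framed primes, such that $\Phi$ is trivial on $\Pi_\infty$, is tame, satisfies (2.1.1) on $T$, and is unramified outside $T\cup U$. For $q\in U$ we call $\Phi(\tau_q)\in B$ the {\em meridian} and $\Phi(\sigma_q)\in B$ the {\em longitude}. If all longitudes vanish, and $N/4$ kills $B$, then $\Phi$ is a Scholz solution.

For $c\in Z^3(G)$ vanishing on $B$, we use (2.1.3) with $\beta_q:=0$ for $q\in U$. This defines
$$\trel(\Phi)\in H_3(G,B).$$
It is functorial, is independent of the $\sigma_q$ for $q\in U$, and is unchanged by enlarging $U$. For a Scholz solution it is the image of $\theta(\Phi)$. Lemma 2.1.4 holds for $\trel$, with the same proof, if $\varepsilon$ vanishes on $B$ and $t_q=0$ for $q\in U$. If $4B=0$, then (1.1.4) gives
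$$ \langle\trel(\Phi),\delta g\rangle=\sum_{q\in U}\Alt(g)(\Phi(\tau_q),\Phi(\sigma_q))\qquad(g\in H^2(B)). \leqno{(2.2.1)}$$

In Sections 3 and 4, $\pi:E\to H$ has abelian kernel $A\neq0$, and the exponent of $E$ divides $N/4$. The lifts of $\rho$, if there are any, form a torsor under $Z^1(\Pi,A)$, whose action we write as $x\varphi$. We fix local lifts $\varphi_v:C_v\to E$ of $\rho$, by lifting the image of a generator of $C_v$.

\hd{3. Kernels of odd order}

In this section no obstruction occurs. The argument is the pigeonhole device of Shafarevich and Neukirch (cf.\ [N], [SW; Theorem 13]). We include it because we have to preserve the given framings.

\st{Proposition 3.1.} {\em If $A$ is a minimal normal subgroup of $E$ of odd order, there is a surjective Scholz solution.}

\pf Let $K\supset L$ be a totally real Galois number field. Complex conjugation is central in $\Gal(K(\zeta_N)/\Q)$ and acts on $A^*$ by $-1$. Hence
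$$ \mbox{a class in $H^1(\Pi,A^*)$ which vanishes on $\Pi_{K(\zeta_N)}$ is zero.} \leqno{(3.2)}$$
In particular $\Sha^1(A^*)=0$, and so $\Sha^2(A)=0$. The problem is locally solvable, so $\rho$ has a lift $\varphi_0$.

Fix $a\neq0$ in $A$. We construct presolutions $\varphi_1,\varphi_2,\dots$ with $U=\{q_1\},\{q_2\},\dots$, where the primes $q_j$ are distinct, $\varphi_j$ has meridian $a$ and some longitude $l_j$, and
$$ \varphi_i(\sigma_{q_j})=\varphi_j(\sigma_{q_i})=-l_i\qquad(i<j).$$
Suppose that $\varphi_i$ is given for $i<j$. We look for $\varphi_j=x\varphi_0$ which is $A$-conjugate to $\varphi_v$ at $v\in T\cup\{\infty\}$, is unramified with Frobenius $-l_i$ at each $q_i$, and is unramified elsewhere except for the meridian $a$ at a new split prime $q$. By (1.1.2) and (1.1.3), it exists if
$$ f(\sigma_q)(a)=\Lambda(f)\quad\mbox{for all } f\in W.$$
Here the finite group $W\subset H^1(\Pi,A^*)$ and the character $\Lambda$ of $W$ do not depend on $q$.

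The map $(\varphi_i)_{i<j}:\Pi_F\to A^{j-1}$ is surjective, since the conjugates of $\tau_{q_i}$ generate the $i$-th factor. Its kernel is $\Pi_{K(\zeta_N)}$, where $K$ is the totally real field cut out by $\rho$ and the $\varphi_i$, $1\le i<j$. If $f(\gamma)(a)=0$ for all $\gamma$ in this kernel, then $f$ vanishes on the kernel, because the conjugates of $a$ generate $A$. Then $f=0$ by (3.2). So the kernel maps onto the dual of $W$. Chebotarev's theorem now gives a prime $q=q_j$ with all the required properties.

Choose $i<j$ with $l_i=l_j$. Write $\varphi_j=x\varphi_i$ and set $\varphi:=(\frac12x)\varphi_i$. This is a presolution with $U=\{q_i,q_j\}$, with both meridians $a/2$ and both longitudes $0$. It is surjective by the minimality of $A$. $\Box$

\hd{4. Kernels of exponent two}

In this section $A$ is an arbitrary elementary abelian $2$-group, and $\eta\in H_3(E)$ satisfies $\pi_*\eta=\theta(\rho)$. We also write $\eta$ for its image in $H_3(E,A)$. We construct a surjective Scholz solution with class $\eta$.

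\st{4.1. Existence of presolutions.} Let $\varepsilon\in Z^2(H,A)$ be a cocycle of the extension. Lifts of $\rho$ correspond to cochains $t$ with $dt=\rho^*\varepsilon$. Let $t_v$ correspond to $\varphi_v$. Since $\pi^*\varepsilon$ is a coboundary and $\theta(\rho)=\pi_*\eta$, we have
$$ \langle\theta(\rho),\varepsilon\cup f\rangle=0,\qquad \langle\theta(\rho),\Sq(u\circ\varepsilon)\rangle=0 \leqno{(4.1.1)}$$
for all $f\in Z^1(H,A^\vee)$ and $u\in(A^\vee)^H$.

\st{Proposition 4.1.2.} {\em There is a presolution $\varphi:\Pi\to E$.}

\pf The class of $\rho^*\varepsilon$ lies in $\Sha^2(A)$. By Chebotarev's theorem, every element of $\Sha^1(A^\vee)$ is inflated from some $f\in H^1(H,A^\vee)$. By (1.1.1) and Lemma 2.1.4 (1), the pairing of these two classes is $\langle\theta(\rho),\varepsilon\cup f\rangle=0$. So there is a global cochain $t$ with $dt=\rho^*\varepsilon$.

In (1.1.2), take ${\cal L}_v=0$ for $v\in T\cup\{\infty\}$ and the unramified subgroup at all other places. Define $\Lambda(f):=\sum_v\inv_v((t-t_v)\cup f)$ for $f\in W$. We claim that $\Lambda$ kills the subgroup $W_0\subset W$ of classes which vanish on $\Pi_F$. We have
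$$ W_0\subset H^1(H,A^\vee)\oplus\Hom((\Z/N)^\times,(A^\vee)^H).$$
The first summand is unramified outside $T$, so it lies in $W$. It is killed by $\Lambda$, by Lemma 2.1.4 (1) and (4.1.1).

Write an element of the second summand as $\sum_k u_k\otimes(d_k)$. Here the $u_k$ form a basis of $(A^\vee)^H$, and $(d_k)$ is the Kummer class of a squarefree integer $d_k$ dividing $N$. At a prime $v\mid N$, its pairing with the unramified cocycle having value $a\in A$ at Frobenius is $\sum_k u_k(a)\,\mathrm{ord}_v(d_k)$. So it lies in $W$ only if every $d_k=\pm1$, that is, only if it has the form $u\otimes\chi$. Then $\Lambda$ kills it, by Lemma 2.1.4 (2) and (4.1.1). This proves the claim.

The common kernel of the functionals $f\mapsto f(\gamma)(a)$, for $\gamma\in\Pi_F$ and $a\in A$, is $W_0$. Hence $\Lambda$ is a sum of such functionals. By Chebotarev's theorem, $\Lambda(f)=\sum_{q\in U}f(\sigma_q)(a_q)$ for a finite set $U$ of split framed primes and some $a_q\in A$. By (1.1.2) and (1.1.3), we can modify $t$ by a cocycle to obtain a presolution with meridians $a_q$. $\Box$

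\st{4.2. Linear classes.} Next we adjust the values of $\trel$ on the linear classes of 1.2.

\st{Proposition 4.2.1.} {\em There is a presolution $\varphi$ such that $\langle\trel(\varphi),c\rangle=\langle\eta,c\rangle$ for every linear class $c\in H^3(E,A)$.}

\pf Start with any presolution $\varphi$, and frame all remaining split primes arbitrarily. Let ${\cal X}$ be the group of cocycles $x\in Z^1(\Pi,A)$ which are coboundaries at the places of $T\cup\{2,\infty\}$ and are unramified at all other non-split primes. For $x\in{\cal X}$, both $x\varphi$ and $(x,\rho):\Pi\to A\rtimes H$ are presolutions. For a linear class $c$ we set
$$ V_c(x):=\langle\trel(x\varphi)-\trel(\varphi),c\rangle .$$
By Lemma 1.2.1, this is the value of $\trel(x,\rho)$ on the class $\Sq(f\cup x)+b\cup x$ of that lemma. We omit $\rho^*$ from the notation and put
$$\xi:=\chi\cup f+b\in Z^2(\Pi,A^\vee).$$

We choose local cochains $s_v=s_v'+s_v''$ with $ds'_v=\chi\cup f$ and $ds_v''=b$. By (2.1.2), $s''_v$ can be taken on $C_v$, and equal to $0$ at split primes. We take $s'_v=0$ at $T$, at $\infty$ and at split primes, where $\chi\cup f=0$. At the other odd primes we take $s'_v$ unramified. A cochain $s'_2$ exists by local duality, because $f$ is unramified at $2$ and $\chi$ is orthogonal to unramified characters. We claim that
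$$ V_c(x)=\sum_v\inv_v(\beta-s_v\cup x),\qquad\mb{}d\beta=\xi\cup x. \leqno{(4.2.2)}$$

Let $dt=f\cup x$ on $\Pi$ and $dt_v=f\cup x$ locally, with $t_v=0$ at split primes and $t_v$ defined on $C_v$ at the other places. Let $d\beta''=b\cup x$ on $\Pi$. Lemma 2.1.4 gives
$$V_c(x)=\sum_v\inv_v\bigl(\chi\cup t+\beta''-\chi\cup t_v-s''_v\cup x\bigr).$$
We may take $\beta=\chi\cup t+\beta''$, so it remains to see that the cocycle $\chi\cup t_v+s'_v\cup x$ has invariant $0$. For $v\neq2$ it is zero or unramified. At $2$ we have $x=da$ for some $a\in A$. We may take $t_2=f\cup a$, and then the cocycle is $d(s'_2\cup a)$. This proves (4.2.2). In particular, $V_c(x)$ is additive in $x$ as well as in $c$.

Suppose now that $V_c=0$ on ${\cal X}$. The group ${\cal X}$ contains the cocycles representing $\Sha^1(A)$. By (4.2.2) and (1.1.1), $\xi=ds$ for a cochain $s$ on $\Pi$. Hence
$$\sum_v\inv_v((s-s_v)\cup x)=0\qquad(x\in{\cal X}).$$
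Let $\Sigma$ be a finite set of split primes. By (1.1.2) there is $y\in H^1(\Pi,A^\vee)$ such that $s-y-s_v$ is unramified for $v\notin T\cup\{2,\infty\}$ and zero for $v\in\Sigma$. Only finitely many classes $y$ satisfy the first condition, so one of them works for every $\Sigma$. After replacing $s$ by $s-y$, we may assume that $s$ vanishes on $\Pi_q$ for every split $q$.

The cocycle $\xi$ is inflated from $\Gal(F/\Q)$, and $s$ defines a homomorphism from $\Pi$ to the corresponding extension of $\Gal(F/\Q)$ by $A^\vee$. By Chebotarev's theorem this homomorphism kills $\Pi_F$, so the extension splits. Thus $\chi\cup f+b=0$ in $H^2(H\times(\Z/N)^\times,A^\vee)$. The K\"unneth formula gives $[f]=0$ and $[b]=0$.

Write $f(h)=hu-u$ with $u\in A^\vee$. The linear class $\delta(u^2)$ pairs to zero with $\eta$, and with $\trel$ of every presolution by (2.2.1). So the same argument applies to $c-\delta(u^2)$, whose leading cocycle is zero. It shows that the second term of this class is zero too. The class is therefore inflated from $H$, and $\trel(\varphi)$ and $\eta$ agree on it because both map to $\theta(\rho)$.

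We have shown that $\eta-\trel(\varphi)$ kills every linear class $c$ with $V_c=0$. By linear algebra there is $x\in{\cal X}$ with $\langle\eta-\trel(\varphi),c\rangle=V_c(x)$ for all linear $c$. We replace $\varphi$ by $x\varphi$. $\Box$

\medskip
We fix $\varphi$ as in Proposition 4.2.1, with its set $U$. Twisting it by a cocycle which comes from a free module preserves the property just obtained.

\st{Lemma 4.2.3.} {\em Let $\alpha:P\to A$ be as in 1.2, and let $(Y,\rho):\Pi\to P\rtimes H$ be a presolution. Then $\trel((\alpha Y)\varphi)$ and $\eta$ agree on linear classes.}

\pf By Lemma 1.2.1, it suffices to show that $b\cup x$ and $\Sq(f\cup x)$ pull back to zero in $H^3(P\rtimes H,P)$. The module $P^\vee$ is free over $\F[H]$. So $b$ becomes a coboundary $db'$, and $b\cup x$ becomes the coboundary of $b'\cup x$, which vanishes on $P$. Likewise $f$ becomes $du$ for some $u\in P^\vee$, and $f\cup x$ becomes $\delta u$. Finally $\Sq\delta u=\delta\Sq u=0$, since $u$ lifts to $\Z/4$. $\Box$

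\st{4.3. Elementary cocycles.} Let $w\mapsto\overline w$ be the involution of $R=(\Z/4)[H]$ given by $h\mapsto h^{-1}$. An {\em elementary cocycle} is a cocycle $Y\in Z^1(\Pi,R)$, together with a split framed prime $q\notin U$, such that $Y$ is a coboundary at the places of $T\cup\{\infty\}$, is unramified at all other primes except $q$, and satisfies $Y(\tau_q)=1$. The values of one elementary cocycle at the Frobenius of another are their {\em linking numbers}.

\st{Lemma 4.3.1.} {\em Let $Y_1,\dots,Y_r$ be elementary cocycles with distinct primes $q_1,\dots,q_r$. Let $w_u$ $(u\in U)$ and $w_i,w_i'$ $(1\leq i\leq r)$ be elements of $R$ with $w_i'\equiv\overline{w_i}\bmod2$. There is an elementary cocycle $Y$, whose prime $q$ lies outside any given finite set, such that}
$$ Y(\sigma_u)=w_u,\qquad Y(\sigma_{q_i})=w_i,\qquad Y_i(\sigma_q)=w_i'.$$

\pf Let $(\;,\;)$ be the $\Z/4$-valued form on $R$ for which $H$ is an orthonormal basis. It identifies $R^*$ with the twist of $R$ by the cyclotomic character modulo $4$. In (1.1.2), take ${\cal L}_v=0$ on $T\cup U\cup\{q_1,\dots,q_r,\infty\}$ and the unramified subgroup elsewhere. By (1.1.3) and Chebotarev's theorem, it suffices to find $\gamma\in\Pi_F$ with $Y_i(\gamma)=w_i'$ for all $i$ and
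$$ (1,f(\gamma))=\Lambda(f):=\sum_{u\in U}(w_u,f(\tau_u))+\sum_i(w_i,f(\tau_{q_i}))\qquad(f\in W).$$
By duality for finite abelian groups, we must show the following: if $f\in W$ and $n_i\in R$ satisfy $(1,f(\gamma))=\sum_i(n_i,Y_i(\gamma))$ for all $\gamma\in\Pi_F$, then $\Lambda(f)=\sum_i(n_i,w_i')$.

Conjugating $\gamma$ by elements of $\Pi$ which fix $\zeta_N$, we find
$$ f(\gamma)=\sum_iY_i(\gamma)\overline{n_i}\qquad(\gamma\in\Pi_F).$$
Complex conjugation changes the sign of the left side and fixes the right side. So $2f=0$ on $\Pi_F$. Evaluating on inertia, we obtain $f(\tau_u)=0$ and $f(\tau_{q_i})=\overline{n_i}$, and hence $2n_i=0$. Therefore $\Lambda(f)=\sum_i(n_i,\overline{w_i})=\sum_i(n_i,w_i')$. $\Box$

\medskip
Lemma 4.3.1 says nothing about invariants of $Y$ alone, such as $Y(\sigma_q)$. We keep these constant by the usual argument for the indivisibility of the Rado graph. A {\em linking matrix} is a family $\lambda=(\lambda_{ij})_{i\neq j}$ in $R$, with $1\leq i,j\leq n$, such that $\lambda_{ij}\equiv\overline{\lambda_{ji}}\bmod 2$.

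\st{Lemma 4.3.2.} {\em For $1\leq i\leq n$, let ${\cal Y}_i$ be the set of elementary cocycles with prescribed values at the $\sigma_u$, $u\in U$. Colour each ${\cal Y}_i$ with finitely many colours. Then there are colours $\kappa_1,\dots,\kappa_n$ with the following property. For every linking matrix $\lambda$ there are $Y_i\in{\cal Y}_i$ of colour $\kappa_i$, with distinct primes $q_i$, such that $Y_j(\sigma_{q_i})=\lambda_{ij}$ for all $i\neq j$.}

\pf By a {\em condition} we mean a finite list of elementary cocycles with distinct primes, a pair $(w,w')$ as in Lemma 4.3.1 for each of them, and a finite set of primes to be avoided. By that lemma, every condition is satisfied by some member of ${\cal Y}_i$.

Fix $i$, start from the empty condition, and go through the colours one at a time. Whenever possible, enlarge the condition so that no member of ${\cal Y}_i$ of the current colour satisfies it. This cannot succeed for all colours. So there are a condition $Z_i$ and a colour $\kappa_i$ such that every enlargement of $Z_i$ is satisfied by a member of ${\cal Y}_i$ of colour $\kappa_i$.

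Given $\lambda$, choose $Y_1,\dots,Y_n$ in turn. At step $i$, enlarge $Z_i$ by the required linking numbers with $Y_1,\dots,Y_{i-1}$, and avoid their primes and all primes occurring in $Z_1,\dots,Z_n$. $\Box$

\st{4.4. A decomposition formula.} We need a value for every $c\in Z^3(E)$ on every presolution. For each homomorphism $\psi:D\to A$ we fix $\beta_\psi\in C^2(D)$ with $d\beta_\psi=\psi^*c$. This is possible because $H^*(A)$ is generated in degree one and any product of three classes in $H^1(D)$ is zero. We choose $\beta_\psi=0$ if $\psi=0$ or if $c$ vanishes on $A$. We may also require $\beta_\psi$ to factor through $D/\langle z\rangle\simeq\Z/4$ when $\psi\neq0$ kills an element $z\in\{\tau,\sigma,\sigma+\tau\}$.

For a presolution $\varphi'$ we define $CS_c(\varphi')$ by (2.1.3), using at each auxiliary prime $q$ the cochain $\beta_\psi$ for the map $\psi$ induced by $\varphi'|_{\Pi_q}$. Adding auxiliary primes at which $\varphi'$ is unramified does not change it. It equals $\langle\trel(\varphi'),c\rangle$ if $c$ vanishes on $A$. Suppose that each longitude is $0$ or equal to the meridian. Replacing $\sigma_q$ by $\sigma_q\tau_q$ wherever the longitude is nonzero turns $\varphi'$ into a Scholz solution, whose fundamental class takes the value $CS_c(\varphi')$ on $c$.

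Let $n:=2(\#A-1)$, and let $a_1,\dots,a_n$ be a list of the nonzero elements of $A$ followed by the same list again. Choose $w_{u,i}\in R$ with
$$\sum_i w_{u,i}a_i=\varphi(\sigma_u)\qquad(u\in U).$$
Let ${\cal Y}_i$ be the set of elementary cocycles with $Y(\sigma_u)=w_{u,i}$ for $u\in U$. We colour $Y\in{\cal Y}_i$, with prime $q$, by
$$ Y(\sigma_q),\qquad \varphi(\sigma_q),\qquad \bigl(CS_c((Ya_i)\varphi)\bigr)_{c\in Z^3(E)}.$$
Fix colours as in Lemma 4.3.2. For each linking matrix $\lambda$, choose $Y_1,\dots,Y_n$ by that lemma and set
$$ \varphi_\lambda:=(Y_1a_1+\cdots+Y_na_n)\varphi. $$
This is a presolution with auxiliary primes $U\cup\{q_1,\dots,q_n\}$. Its longitudes at $U$ vanish. Its meridian at $q_j$ is $a_j$, so it is surjective. Its longitude at $q_j$ is
$$ l_j=\mathrm{const}+\sum_{i\neq j}\lambda_{ji}a_i. \leqno{(4.4.1)}$$
Here and below, ``const'' denotes a quantity independent of $\lambda$. We write $\lambda_{ji}=\sum_h\lambda_{ji}(h)h$.

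\st{Proposition 4.4.2.} (1) {\em For $c\in H^3(E,A)$ we have}
$$ \langle\trel(\varphi_\lambda),c\rangle=\mathrm{const}+\sum_{i<j}\sum_{h\in H}\lambda_{ji}(h)\,\Alt(c_h)(ha_i,a_j).$$
(2) {\em Let $c\in Z^3(E)$ restrict to the class $\Sq Q$ on $A$, and let $i<j$. Adding $2$ to $\lambda_{ji}$ adds $\Alt(Q)(a_i,a_j)$ to $CS_c(\varphi_\lambda)$.}

\pf Let $\Phi:=(\sum_iY_ip_i,\varphi):\Pi\to P\rtimes E$. In the notation of 1.2, $m\Phi=\varphi_\lambda$, $m_i\Phi=(Y_ia_i)\varphi$ and $m_0\Phi=\varphi$. Hence the values $CS_c(m_i\Phi)$, $0\leq i\leq n$, are constant. At $u\in U$ the meridian and longitude of $\Phi$ are constant. At $q_j$ the meridian is $p_j$ and the longitude is $\sum_{i\neq j}\lambda_{ji}p_i$ plus a constant element of $P_j\times A$.

(1) Take $g\in M$ as in Lemma 1.2.2 (1), and regard it as a family of bilinear forms on the $P_i\times P_j$, $i<j$. By (2.2.1),
$$ \langle\trel(\varphi_\lambda),c\rangle=\mathrm{const}+\langle\trel(\Phi),\delta g\rangle=\mathrm{const}+\sum_{i<j}\bigl(g(\lambda_{ji}p_i,p_j)+g(p_i,\lambda_{ij}p_j)\bigr).$$
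Since $\lambda_{ij}\equiv\overline{\lambda_{ji}}\bmod 2$, the coefficient of $\lambda_{ji}(h)$ is
$$ g(hp_i,p_j)+g(p_i,h^{-1}p_j)=(g+hg)(hp_i,p_j)=\Alt(c_h)(ha_i,a_j).$$

(2) By Lemma 1.2.2 (2), $\tilde c=dg$ for a cochain $g$ on $P\rtimes E$. If $\beta_i$ trivializes $(m_i\Phi)^*c$ for $0\leq i\leq n$, then $\Phi^*g+\sum_{i\geq1}\beta_i+(n-1)\beta_0$ trivializes $\varphi_\lambda^*c$. We use this on $\Pi$, and on $C_v$ at every place which is not auxiliary. By (1.1.4) we obtain
$$ CS_c(\varphi_\lambda)=\mathrm{const}+\sum_q J(\Phi_q).$$
Here $q$ runs over the auxiliary primes, $\Phi_q:D\to P\times A$ is induced by $\Phi|_{\Pi_q}$, and
$$ J(\Psi):=\Alt\Bigl(\Psi^*g+\beta_{m\Psi}+\sum_{i=1}^n\beta_{m_i\Psi}+(n-1)\beta_{m_0\Psi}\Bigr)(\tau,\sigma).$$
Adding $2$ to $\lambda_{ji}$ changes only $\Psi:=\Phi_{q_j}$. It becomes $\Psi'$, with $\Psi'(\tau)=\Psi(\tau)=p_j$ and $\Psi'(\sigma)=\Psi(\sigma)+2p_i$. The cochains $\beta_\psi$ in $J$ are unchanged. So
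$$ J(\Psi')-J(\Psi)=\Alt(\Psi'^*g-\Psi^*g)(\tau,\sigma).$$

This expression does not change if we add to $g|_{P\times A}$ a cocycle, or a cochain inflated from $P/2P\times A$. Write $\tilde Q=\sum u\cup u'$ with characters $u,u'$ of $P$. On $P/2P\times A$, the cocycle $\tilde c$ is cohomologous to $\sum(u^2\cup u'+u'^2\cup u)$. We may therefore replace $g$ by
$$\sum(t_u\cup u'+t_{u'}\cup u),$$
where $t_u$ is the second binary digit of a lift $P\to\Z/4$ of $u$, so that $dt_u=u^2$. Now $\Psi'^*t_u-\Psi^*t_u$ is the character of $D$ with values $0$ at $\tau$ and $u(p_i)$ at $\sigma$. Hence the difference equals
$$\sum\bigl(u(p_i)u'(p_j)+u'(p_i)u(p_j)\bigr)=\Alt(\tilde Q)(p_i,p_j)=\Alt(Q)(a_i,a_j).\quad\Box$$

\st{4.5. Choice of linking numbers and framings.} We can now complete the construction.

\st{Theorem 4.5.1.} {\em There is a surjective Scholz solution with fundamental class $\eta$.}

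\pf {\em Step 1: linking numbers modulo $2$.} The entries $\lambda_{ji}$ with $i<j$ may be chosen freely. By (4.4.1) and Proposition 4.4.2 (1), the element
$$ \bigl((l_j)_j,\;\trel(\varphi_\lambda)\bigr)\in\Bigl(\bigoplus_jA/\langle a_j\rangle\Bigr)\oplus H_3(E,A)$$
is an affine function of these entries modulo $2$. We claim that it takes the value $(0,\eta)$. It suffices to show that any linear functional which is constant on the image takes this constant value at $(0,\eta)$.

Such a functional is given by $c\in H^3(E,A)$ and $\nu_j\in A^\vee$ with $\nu_j(a_j)=0$. It is constant if and only if
$$ \Alt(c_h)(ha_i,a_j)=\nu_j(ha_i)+\nu_i(h^{-1}a_j)\qquad(i<j,\;h\in H). \leqno{(4.5.2)}$$
Taking $h=1$ gives $\nu_i(a_j)=\nu_j(a_i)$. So $\nu_i$ depends only on $a_i$, and linearly. Thus $\nu_i=\nu(a_i,\cdot)$ for an alternating form $\nu$ on $A$. Every ordered pair of nonzero elements of $A$ occurs as $(a_i,a_j)$ with $i<j$. Hence (4.5.2) says that $\Alt(c_h)=\nu+h\nu$ for all $h$.

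Choose $Q\in H^2(A)$ with $\Alt(Q)=\nu$. Then $c+\delta Q$ is a linear class. By (2.2.1), the vanishing of the longitudes at $U$, and Lemma 4.2.3, we have
$$ \sum_j\nu_j(l_j)+\langle\trel(\varphi_\lambda),c\rangle=\langle\trel(\varphi_\lambda),c+\delta Q\rangle=\langle\eta,c+\delta Q\rangle=\langle\eta,c\rangle .$$
This proves the claim.

Fix $\lambda$ modulo $2$ accordingly. After the change of Frobenius lifts described in 4.4, each remaining $\varphi_\lambda$ is a Scholz solution. It satisfies $\langle\theta(\varphi_\lambda),c\rangle=CS_c(\varphi_\lambda)$ for all $c$, and
$$ \langle\theta(\varphi_\lambda),c\rangle=\langle\eta,c\rangle\qquad\mbox{whenever } c\in H^3(E)\mbox{ and } c|_A=0. \leqno{(4.5.3)}$$

{\em Step 2: linking numbers modulo $4$.} For $a\neq0$ in $A$, let $[a]\in H_3(E)$ be the image of the generator of $H_3(\langle a\rangle)$. Let $I$ be the span of these classes. For $c\in H^3(E)$, the pairing $\langle[a],c\rangle$ is the value of the cubic form $c|_A$ at $a$. In coordinates $u_k$ on $A$, the cubic forms which vanish at every point are spanned by the forms
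$$u_k^2u_l+u_ku_l^2=\Sq(u_ku_l).$$
Hence every $c$ orthogonal to $I$ satisfies $c|_A=\Sq Q$ for some $Q\in H^2(A)$.

We may still add $0$ or $2$ to each $\lambda_{ji}$ with $i<j$. By Proposition 4.4.2 (2), $\theta(\varphi_\lambda)\bmod I$ is an affine function of these choices. Suppose that $c$ is orthogonal to $I$ and is constant on the image. Then $\Alt(Q)=0$, so $Q$ is a square and $c|_A=\Sq Q=0$. By (4.5.3), the constant is $\langle\eta,c\rangle$. Therefore some choice gives $\theta(\varphi_\lambda)\equiv\eta\bmod I$.

{\em Step 3: framings.} Let $q=q_j$, so that $\varphi_\lambda(\Pi_q)=\langle a_j\rangle$. Replacing $\sigma_q$ by $\sigma_q\tau_q^2$ preserves the Scholz condition and affects only the term at $q$ in (2.1.3). Let $u$ be the nontrivial character of $\langle a_j\rangle$. Up to a coboundary on this group, $c$ restricts to $\langle[a_j],c\rangle u^3$. For $u^3$ we may take $\beta_q=t\cup\varphi_\lambda^*u$, where $t$ is the second binary digit of the character $\Pi_q\to\Z/4$ with $\tau_q\mapsto1$ and $\sigma_q\mapsto0$.

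The change of $\sigma_q$ adds the nontrivial unramified character to $t$. By (1.1.3), it therefore adds $[a_j]$ to $\theta(\varphi_\lambda)$. Since the $[a_j]$ span $I$, such changes make $\theta(\varphi_\lambda)$ equal to $\eta$. The framings at $T$ have not been altered. $\Box$

\hd{5. Proofs of the main results}

In this section we combine Proposition 3.1 and Theorem 4.5.1.

\medskip\noindent
{\it Proof of Theorem 0.2.} Necessity follows from the functoriality of $\theta$, because $\rho$ is trivial at the framed primes added by a Scholz solution.

For sufficiency we use induction on the order of $\ker\pi$. Let $A$ be a minimal normal subgroup of $E$ contained in $\ker\pi$. It is elementary abelian. By induction there is a surjective Scholz solution $\rho':\Pi\to E/A$ whose class is the image of $\eta$. If $A$ is a $2$-group, we apply Theorem 4.5.1 to $\rho'$. If $A$ has odd order, Proposition 3.1 gives a surjective Scholz solution $\varphi$ lifting $\rho'$. In this case $H_3(E)\to H_3(E/A)$ is bijective, and so $\theta(\varphi)=\eta$. $\Box$

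\medskip\noindent
{\it Proof of Corollary 0.3.} (1) If $\theta(\rho)=0$, take $\eta=0$. Conversely, write $H={\cal F}/{\cal R}$ with ${\cal F}$ free of finite rank, and let $E:={\cal F}/{\cal R}^2[{\cal R},{\cal R}]$. The exponent of $E$ divides $N/4$. By the cup product reduction theorem ([EM]), every class in $H^3(H)$ is the cup product of the class of this extension with a class of degree one. So $\pi^*=0$ on $H^3(H)$, and $\pi_*=0$ on $H_3(E)$. If this problem has a Scholz solution, then $\theta(\rho)=0$.

(2) Apply Theorem 0.2 with $H=1$ and $T=\emptyset$.

(3) Choose a decreasing sequence of open normal subgroups $\Gamma_i$ of $\Gamma$ with trivial intersection, starting from the kernel of $\Gamma\to H$. Apply Theorem 0.2 with $\eta=0$ to each $\Gamma/\Gamma_{i+1}\to\Gamma/\Gamma_i$ in turn. The limit is a surjection $\Pi\to\Gamma$ which lifts $\rho$, is tame, and is trivial on $\Pi_\infty$. A prime $q$ which is framed at some stage keeps its framing, so its decomposition group is generated by the image of $\tau_q$. All other primes are unramified. For the last assertion take $H=1$ and $N$ equal to $8$ times the exponent of $\Gamma$. $\Box$

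\bigskip\noindent
{\bf References}
\begin{flushleft}
{[CS]} M. Carlson, T. Schlank, The unramified inverse Galois problem and cohomology rings of totally imaginary number fields. arXiv:1612.01766.\\
{[CKKPY]} H.-J. Chung, D. Kim, M. Kim, J. Park, H. Yoo, Arithmetic Chern-Simons theory II. arXiv:1609.03012.\\
{[D]} J. L. Demeio, Solvable descent and the Grunwald problem for solvable groups. arXiv:2604.18099.\\
{[EM]} S. Eilenberg, S. MacLane, Cohomology theory in abstract groups I. Ann. of Math. {\bf 48} (1947), 51--78.\\
{[HW]} Y. Harpaz, O. Wittenberg, Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse. J. Amer. Math. Soc. {\bf 33} (2020), 775--805.\\
{[HKM]} H. Hirano, J. Kim, M. Morishita, On arithmetic Dijkgraaf-Witten theory. arXiv preprint, 2021.\\
{[Ki]} M. Kim, Arithmetic Chern-Simons theory I. arXiv:1510.05818.\\
{[Mi]} J. S. Milne, Arithmetic Duality Theorems. Academic Press, 1986.\\
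{[N]} J. Neukirch, On solvable number fields. Invent. Math. {\bf 53} (1979), 135--164.\\
{[NSW]} J. Neukirch, A. Schmidt, K. Wingberg, Cohomology of Number Fields. Second edition, Springer, 2008.\\
{[Rd]} L. R\'edei, Ein neues zahlentheoretisches Symbol mit Anwendungen auf die Theorie der quadratischen Zahlk\"orper I. J. Reine Angew. Math. {\bf 180} (1939), 1--43.\\
{[Re]} H. Reichardt, Konstruktion von Zahlk\"orpern mit gegebener Galoisgruppe von Primzahlpotenzordnung. J. Reine Angew. Math. {\bf 177} (1937), 1--5.\\
{[SaW]} W. Sawin, M. M. Wood, Distributions of unramified extensions of global fields. arXiv:2602.21032.\\
{[Sm]} P. Schmid, Realizing $2$-groups as Galois groups following Shafarevich and Serre. Algebra Number Theory {\bf 12} (2018), 2387--2401.\\
{[SW]} A. Schmidt, K. Wingberg, \v{S}afarevi\v{c}'s theorem on solvable groups as Galois groups. arXiv:math/9809211.\\
{[Sc]} A. Scholz, Konstruktion algebraischer Zahlk\"orper mit beliebiger Gruppe von Primzahlpotenzordnung I. Math. Z. {\bf 42} (1937), 161--188.\\
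{[Se]} J.-P. Serre, Topics in Galois Theory. Jones and Bartlett, 1992.\\
{[Sh]} I. R. Shafarevich, Construction of fields of algebraic numbers with given solvable Galois group. Izv. Akad. Nauk SSSR Ser. Mat. {\bf 18} (1954), 525--578.
\end{flushleft}

\end{document}
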